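\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\pf}{\noindent{\bf Proof}\\}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pp}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Rigidity versus mild mixing]{Rigidity versus mild mixing in almost every direction on a translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide, for every translation surface, whether its linear flow is rigid in almost every direction. This is the case when the $SL_2(\R)$-orbit closure of the surface contains a branched cover of a torus. In all other cases the flow is mildly mixing in almost every direction: it has no nonconstant rigid function. The result applies in particular to the unfolding of every rational polygon.
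\end{abstract}
\maketitle

In 1984 W.A. Veech \cite{ve} showed that almost every interval exchange transformation is rigid, and the same holds for the vertical flow of almost every translation surface in a stratum. This says nothing about a given surface, such as the unfolding of a rational billiard. S. Ferenczi and P. Hubert studied the question on covers of tori: first square-tiled surfaces \cite{fh1}, then the finite extensions of rotations which generalize the examples of Veech and Sataev \cite{fh2}. These systems are rigid as soon as the angle has unbounded partial quotients, hence for almost every angle. The non-rigid examples of \cite{fh1,fh2}, like the mildly mixing ones of \cite{fll,rob}, come from conditions of bounded type, which hold for a null set of directions.

For weak mixing the corresponding question is settled. After the work of A. Avila with G. Forni \cite{af} and with V. Delecroix \cite{ad}, F. Arana-Herrera, J. Chaika and G. Forni \cite{acf} determined all the surfaces which are weakly mixing in almost every direction. We do the same for rigidity and for mild mixing. It turns out that covers of tori are the only source of typical rigidity.

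\begin{theorem}\label{main}
Let $M$ be a translation surface and $\cM$ the closure of its $SL_2(\R)$-orbit.
\begin{itemize}
\item If $\cM$ contains a branched cover of a torus, the flow on $M$ is rigid in almost every direction.
\item Otherwise, the flow on $M$ is mildly mixing in almost every direction.
\end{itemize}
\end{theorem}

The first case is the one where $\cM$ is arithmetic, that is, defined over $\Q$. No lattice property or genericity of $M$ is assumed. For example:

\begin{corollary}\label{g2}
A surface of genus two is mildly mixing in almost every direction if it is an eigenform for real multiplication by a real quadratic field, and rigid in almost every direction otherwise.
\end{corollary}

The first half of Theorem \ref{main} is a short consequence of \cite{ce} and \cite{w2}. For the second half we compare, as in \cite{fh1,fh2}, the orbit of a point $p$ with the orbit of its image at a large time $t$, and we do so at all scales between $t$ and $1$. The difficulty is that rigid directions can exist on non-arithmetic surfaces \cite{fh1}, and that a typical direction imitates any given one on arbitrarily long ranges of scales. We show first that a definite proportion of the pairs separate near the scale $t$, however degenerate the surface is at that scale. Then we show that very few of them come together again at lower scales. Finally, a function which does not see these separations has its spectrum in a set of frequencies which, for almost every direction, is reduced to $0$. Each of the three steps uses the Galois conjugates of the tangent bundle of $\cM$.

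Several tools are borrowed. Conjugate bundles were used against eigenvalues in \cite{ad}, and the last step is a version of Veech's criterion \cite{ve} combined with the Erd\H os--Kahane counting argument, as in \cite{bs}. The subharmonicity of the Hodge norm comes from \cite{fo}. Lemma \ref{dio} adapts the simplex lemma of Diophantine approximation, Proposition \ref{pairs} uses the idea of the Fine--Wilf theorem, and Lemma \ref{crit} ends with the standard estimate for mean porous sets.

\section{Definitions}

\subsection{Translation flows}
A translation surface $M$ is a compact connected Riemann surface with a nonzero holomorphic form $dx+i\,dy$. We normalize its area to $1$. We denote by $\Sigma$ the set of zeros, by $\varphi_t$ the vertical flow and by $\chi_t$ the horizontal flow. An orbit or segment is {\em regular} if it avoids $\Sigma$.

\begin{definition}
A function $f\in L^2(M)$ is {\em rigid} if $f\circ\varphi_{t_n}\to f$ for some sequence $t_n\to+\infty$. The flow is {\em rigid} if one sequence works for all $f$, and {\em mildly mixing} if all rigid functions are constant.
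\end{definition}

The classes of $dx$ and $dy$ are written $x$ and $y$; the {\em holonomy} of a chain $\gamma$ is $(x(\gamma),y(\gamma))$. We identify $H_1$ and $H^1$ by Poincar\'e duality, and write $\langle\ ,\ \rangle$ for the intersection form and $\|\ \|$ for the Hodge norm. We put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_u=\begin{pmatrix}1&u\\0&1\end{pmatrix}.$$
Along an orbit of $SL_2(\R)$ we identify the points of the surfaces, and their cohomology groups. The Hodge norm is invariant by rotations, and $g_t$ changes it by a factor at most $e^{|t|}$ \cite{fo}. On a compact set of surfaces, the norm of a closed curve is at most a constant times its flat length.

\subsection{Orbit closures}
By \cite{emm}, $\cM$ is given in period coordinates by real linear equations, and carries an ergodic invariant probability $\mu$ in the Lebesgue class. We pass when necessary to a finite cover of its normalization. We use the following results.

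\begin{itemize}
\item[(F1)] \cite{w1,fi} The field of definition $k$ of $\cM$ is a totally real number field. It is the intersection of the holonomy fields of the surfaces of $\cM$; thus $k=\Q$ if and only if $\cM$ contains a cover of a torus. Let $H^{\id}\subset H^1(M;\R)$ be the projection of the tangent space of $\cM$; it contains $x$ and $y$. Its Galois conjugates $H^\sigma$ are flat, invariant by the Hodge star and mutually orthogonal. Their sum $H$ is defined over $\Q$.
\end{itemize}

Let $\Gamma$ be the orthogonal projection of $H^1(M;\Z)$ to $H$. It is a lattice of constant covolume, and every closed curve has a {\em class in $\Gamma$}. An element $\alpha\in k$ acts on $H^\sigma$ by $\sigma(\alpha)$, and an order of $k$ preserves $\Gamma$. All the components $v^\sigma$ of a nonzero $v\in\Gamma$ are nonzero.

\begin{itemize}
\item[(F2)] \cite[Theorem 1.2]{efw} Let $E$ be the plane $\R x+\R y$, its orthogonal in $H^{\id}$, or one of the $H^\sigma$, $\sigma\neq\id$. The algebraic hull of the $SL_2(\R)$-cocycle on $E$ is $Sp(E)$.
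\item[(F3)] \cite[Theorem 2.11, Proposition 2.13]{emm} Given $\phi\in C_c(\cM)$ and $\epsilon>0$, there are $b>0$ and $f:\cM\to[1,\infty]$ with the following properties. The function $f$ is finite at $M$, its sublevel sets are relatively compact, and $\log f$ is Lipschitz along orbits. For any $c,R>0$ and all $T$ large enough,
$$\int_0^1 f(g_Th_uM')\,du\leq cf(M')+b\quad\text{for all }M'\in\cM,$$
$$\Big|\frac1T\int_0^T\!\!\int_0^1\phi(g_th_uM')\,du\,dt-\int\phi\,d\mu\Big|<\epsilon\quad\text{if }f(M')\leq R.$$
(The first inequality is stated there for circle averages, which dominate these up to a constant.)
\item[(F4)] \cite{mo}, \cite[Lemma 3.3]{aw} A surface is {\em primitive} if it admits no translation cover of degree $>1$ onto another surface. A surface which is not a cover of a torus has a translation cover onto a primitive surface, which factors through every other translation cover defined on it.
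\end{itemize}

{\em The letters $C$ and $c$ denote positive constants, which may change from line to line.}

\section{Arithmetic surfaces and covers}

\begin{pp}\label{rig}
If $k=\Q$, the flow on $M$ is rigid in almost every direction.
\end{pp}
\pf
Take a cylinder of $M$ and its equivalence class of $\cM$-parallel cylinders. By \cite[Theorems 5.1 and 7.1]{w2}, their circumferences have ratios in $k=\Q$, and we can stretch their heights by a common factor without leaving $\cM$. After rescaling and rotating, we get a surface of $\cM$ on which they are vertical and have total area greater than $1-\epsilon$. Suitable multiples of their core curves have the same holonomy $(a,b)$ on all nearby surfaces of $\cM$. Hence there is a nonempty open set $\cU\subset\cM$ on which $\varphi_b=\chi_{-a}$ on a set of measure greater than $1-\epsilon$, with $|a|\leq1\leq b$.

By \cite[Theorem 1.1]{ce}, for almost every rotation $M'$ of $M$ we have $g_sM'\in\cU$ for arbitrarily large $s$. Then, on $M'$, the map $\varphi_{be^s}$ moves the points of a set of measure $1-\epsilon$ by at most $e^{-s}$. We let $\epsilon$ tend to $0$ along a sequence.\qed\\

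\begin{lemma}\label{cov}
Let $M\to M_0$ be a translation cover. If the vertical flow is ergodic on $M$ and mildly mixing on $M_0$, it is mildly mixing on $M$.
\end{lemma}
\pf
The bounded functions on $M$ which are rigid along a given sequence form an invariant self-adjoint algebra. Their averages on the fibres are rigid on $M_0$, hence constant. So an orthonormal family in this algebra is orthonormal on almost every fibre, and the algebra has finite dimension. It is generated by a finite partition, whose atoms are invariant by continuity of the flow. By ergodicity it contains only constants. Unbounded rigid functions are treated by truncation.\qed\\

Almost every direction is ergodic \cite{kms}. A translation cover identifies the bundles $H^{\id}$ of the two orbit closures, so it does not change $k$. Thus {\em we suppose from now on that $k\neq\Q$ and that $M$ is primitive}. Then $\mu$-almost every surface is primitive, since the other ones form a closed invariant subset of $\cM$ which does not contain $M$.

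We fix an embedding $\sigma\neq\id$, a nonzero class $\eta\in H^\sigma$, and a smooth closed form $\beta$ on $M$ in the class $\eta$ which vanishes near $\Sigma$.

\section{Renormalizing a random direction}

\subsection{Levels}
Up to constant time changes, the vertical flows of the $h_uM$, $0\leq u\leq1$, are the flows of $M$ in an arc of directions. As we can rotate $M$, it is enough to study them. We choose $u$ uniformly at random.

A large $T$, with $e^{2T}$ an integer, will be fixed in Lemma \ref{drift}. Let $u_j$ be $u$ truncated after $j$ digits in base $e^{2T}$, and let $\cF_j$ be the $\sigma$-algebra generated by $u_j$. The surface of {\em level} $j$ is $M_j=g_{jT}h_uM$. It is the image of $\bar M_j=g_{jT}h_{u_j}M$ by some $h_{u'}$, $0\leq u'<1$.

Let $\|\ \|_j$ be the Hodge norm of $\bar M_j$; it is $\cF_j$-measurable, and comparable to that of $M_j$. It changes by a factor at most $e^\Lambda$ from one level to the next, where $\Lambda=T+C$. The class $y$ of $M_0$ does not depend on $u$, and $\|y\|_j=e^{jT}$. For a subspace $W$, $\|W\|_j$ is the norm of a fixed generator of its top exterior power. Let $\ell_j$ be the least norm $\|v\|_j$ of a nonzero $v\in\Gamma$; by Minkowski's theorem $\ell_j\leq C$.

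\begin{definition}
For $n\leq s$, the {\em window} $(s,n)$ is the set of levels $s-n<j\leq s$. An event depending on $s$ and $n$ is {\em rare} if its probability is at most $Ce^{-cn}$, uniformly in $s$.
\end{definition}

\begin{lemma}\label{marg}
Let $Z_j\geq1$ be $\cF_j$-measurable, with $\E(Z_{j+1}|\cF_j)\leq(1-c)Z_j+B$. For each $\epsilon$ there is $R=R(c,B,\epsilon)$ such that it is rare that $Z_j>R$ at more than $\epsilon n$ levels of $(s,n)$.
\end{lemma}
\pf
The $\E Z_j$ are bounded. Put $Z'_j=Z_j+R_0$, with $R_0=4B/(c\epsilon)$. The conditional expectation of $Z'_{j+1}$ is at most $(1+c\epsilon/4)Z'_j$, and at most $(1-c/2)Z'_j$ when $Z_j>R_0+2B/c$. Dividing by the product of these factors gives a supermartingale. By Markov's inequality, the probability is at most $C(1+c\epsilon/4)^n(1-c/2)^{\epsilon n}$.\qed

\subsection{Expansion}
A {\em test space} is either a line of $H$, or a direct sum of nonzero proper subspaces, one in each conjugate of $H^{\id}$.

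\begin{lemma}\label{drift}
We can choose $T\geq1$, a compact set $K_0\subset\cM$ containing $M$, $\cF_j$-measurable variables $V_j\geq1$ and constants $B,\kappa,c_1>0$ such that:
\begin{itemize}
\item $\E(V_{j+1}|\cF_j)\leq \frac12V_j+B\,1_{\bar M_j\in K_0}$;
\item for every $\cF_j$-measurable test space $W$,
$$\E(e^{-\kappa X}V_{j+1}|\cF_j)\leq(1-c_1)V_j,\quad\text{where } X=\log\frac{\|W\|_{j+1}}{\|W\|_j}-2T\,1_{\bar M_j\notin K_0}.$$
\end{itemize}
\end{lemma}
\pf
Parametrize the Teichm\"uller disc of a surface $M'$ by $u+ie^{-2t}\mapsto g_th_uM'$, and let $F=\log\|W\|$. As the period map is holomorphic, the Hodge scalar product is a harmonic map from the disc to the space of Euclidean structures. Write it as a matrix $A$, equal to the identity at the point considered. Then $\Delta A=A_1^2+A_2^2$, where the $A_i$ are the derivatives in an orthonormal frame; they are bounded. If $P$ is the orthogonal projection on $W$, we get
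$$2\Delta F=\|(1-P)A_1P\|^2+\|(1-P)A_2P\|^2\geq0.$$

Suppose $\Delta F=0$ on the whole disc. Then $P$ is constant there, so its compressions to the spaces $E$ of (F2) are constant and self-adjoint on the whole disc. The endomorphisms $S$ of $E$ with these two properties form a measurable invariant subbundle, with the invariant Euclidean structure $\operatorname{tr}S^2$. By (F2), for almost every $M'$ they are scalars. But for a test space one of the compressions is nonzero and not invertible.

By compactness of the set of test spaces, there are therefore a nonempty open set $\cU\subset\cM$ and a radius such that the integral of $\Delta F$ on the ball of this radius around a surface of $\cU$ is bounded below, uniformly in $W$. Integration by parts, then Fubini's theorem, give
\begin{align*}
\int_0^1F(u+ie^{-2T})\,du-F(i)&=2\int_0^T\!\!\int_0^1\Delta F\,du\,dt+O(1)\\
&\geq c\int_0^T\!\!\int_0^11_{\cU}(g_th_uM')\,du\,dt-C.
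\end{align*}
Apply (F3) to a bump function supported in $\cU$, and let $K_0$ be the closure of $\{f\leq R\}$. There is $c'>0$, independent of $R$, such that for $T$ large $\E(X|\cF_j)\geq c'T$ when $\bar M_j\in K_0$. Also $\E(f(\bar M_{j+1})|\cF_j)\leq f(\bar M_j)/8+b'$, with $b'$ independent of $T$ and $R$.

We have $|X|\leq CT$. Take $\kappa=\kappa_0/T$ with $\kappa_0$ small. Then $e^{-\kappa X}\leq2$ always, and $\E(e^{-\kappa X}|\cF_j)\leq1-2c_1$ on $K_0$, where $c_1\leq1/4$ does not depend on $T$ or $R$. Put $V_j=f(\bar M_j)+R_0$ with $R_0=2b'/c_1$. Both inequalities hold if $R\geq8(b'+R_0)$. We choose such an $R\geq f(M)$, and then $T$.\qed\\

Let $D\geq1$ bound the diameters of the $M_j$ for which $\bar M_j\in K_0$. Let $o_j$ be the supremum of $|\int_\alpha\beta|$ over the paths $\alpha$ of length at most $D$ in $M_j$. Given $c_0>0$, we say that the level $j$ is {\em $R$-dominant} if
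$$o_i\leq Re^{-c_0(j-i)}\|\eta\|_j\quad\text{for all } 0\leq i\leq j.$$

\begin{corollary}\label{rare}
There is $c_0>0$ such that, for every $\epsilon>0$, the following events are rare.
\begin{itemize}
\item[(a)] $\sum_{s-n\leq j<s}\log(\|W_j\|_{j+1}/\|W_j\|_j)\leq c_0n$, for a given sequence of $\cF_j$-measurable test spaces $W_j$; the constants do not depend on the sequence.
\item[(b)] $\ell_s\leq e^{-\epsilon n}$.
\item[(c)] More than $\epsilon n$ levels of $(s,n)$ have $M_j\notin\cU_L$. Here $(\cU_L)$ is an increasing family of open sets whose union contains a $g_t$-invariant set of full measure, and $L$ is large enough.
\item[(d)] More than $\epsilon n$ levels of $(s,n)$ are not $R$-dominant, for $R$ large enough.
\end{itemize}
\end{corollary}
\pf
Choose $c_0$ with $e^{\kappa c_0}(1-c_1)\leq1-c_1/2$. Then (a) follows by iterating the second inequality of Lemma \ref{drift}. By the first one, the probability that $l$ consecutive $\bar M_j$ lie outside $K_0$ is at most $C2^{-l}$; this gives (b).

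For (c), choose $L$ and a function $0\leq\phi\leq1$ in $C_c(\cM)$, of integral greater than $1-\epsilon/4$, supported on surfaces $M'$ with $g_{-t}M'\in\cU_L$ for $0\leq t\leq T$. Cut the window into blocks of $l$ levels. By (F3) and Lemma \ref{marg}, for $l$ large there is a compact set with two properties. It is rare that more than a proportion $\epsilon/4$ of the blocks start outside it. For a block which starts inside it, the time average of $1-\phi$ along the block has conditional expectation less than $\epsilon/2$. This average is measurable at the end of the block, up to an error which is small for $l$ large. Azuma's inequality concludes.

For (d), let $X_j$ be the variable of Lemma \ref{drift} for $W=\R\eta$, and put
$$Q_j=\max_{0\leq i\leq j}\sum_{i\leq l<j}(c_0-X_l).$$
Since $e^{\kappa Q_{j+1}}\leq1+e^{\kappa(Q_j+c_0-X_j)}$, Lemma \ref{marg} applies to $(e^{\kappa Q_j}+C)V_j$. So it is enough to show that a level with $Q_j$ bounded is dominant.

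Let $0<i\leq j$, and let $i'<i$ be the last level with $\bar M_{i'}\in K_0$. A path of length $D$ in $M_i$ has length at most $De^{T(i-i')}$ in $M_{i'}$, and can be closed there by a path of length at most $D$. Hence
$$o_i\leq o_{i'}+Ce^{T(i-i')}\|\eta\|_{i'}\leq o_{i'}+Ce^{Q_j}e^{-c_0(j-i')}\|\eta\|_j.$$
We iterate down to level $0$, where $o_0\leq C\|\eta\|_0$, and sum the geometric series.\qed

\subsection{Sparse sequences}
In this subsection $\psi$ is either $y$ or $\eta$.

\begin{lemma}\label{dio}
There is $C_1$ such that, if $C_1m\leq s$, then with probability at least $1-Ce^{-cm}$ every nonzero $v\in\Gamma$ with $\|v\|_s\leq e^m$ satisfies $|\langle\psi,v\rangle|>e^{-C_1m}\|\psi\|_s$.
\end{lemma}
\pf
Let $d=\dim H$ and $r=\dim H^{\id}$. Put $m_i=L^im$ and $C_1=(d+1)L^r$, with $L$ a large constant. Let $N(j,a)$ be the $k$-span of the $v\in\Gamma$ such that
$$\|v\|_j\leq e^a\quad\text{and}\quad|\langle\psi,v\rangle|\leq e^{a-C_1m}\|\psi\|_j.$$
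For $m$ large, $N(s,m_r)$ is a proper subspace of $\Gamma\otimes\Q$. Indeed, $\psi$ is an eigenvector of $k$; so otherwise we would have a basis made of lattice vectors satisfying these inequalities up to constants, and Cramer's rule would give $1\leq Ce^{dm_r-C_1m}$.

If the conclusion fails, $N(s,m_0)\neq0$, and so $N(s,m_i)=N(s,m_{i+1})$ for some $i<r$. Let $n=\lfloor m_{i+1}/4\Lambda\rfloor$. The space $N(s-n,m_{i+1}/2)$ lies between these two, so it is equal to them. It spans an $\cF_{s-n}$-measurable test space $W$. The covolume of $\Gamma\cap W$ is at most $Ce^{dm_i}$ at level $s$. By Corollary \ref{rare}(b), outside probability $Ce^{-cm}$ it is at least $e^{-m}$ at level $s-n$. For $L$ large it has thus grown by less than $e^{c_0n}$, and Corollary \ref{rare}(a) applies.\qed\\

The {\em cost} of $w\in\Gamma$ at level $j$ is $\cost_j(w)=\log(1+\|w\|_j/\ell_j)$. The cost of a sequence $(v_j)$ is the sum of the $\cost_j(v_j-v_{j-1})$. Enumerate $\Gamma$, in an $\cF_j$-measurable way, by increasing norm at level $j$. The {\em itinerary} of $(v_j)$ is the list of the ranks of the $v_j-v_{j-1}$ in these enumerations.

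The rank of $w$ is at most $e^{2d\cost_j(w)}$. So, for any $A>1$, the sequences of length $n$ and cost at most $\epsilon n$ have at most $e^{2Ad\epsilon n}\zeta(A)^n$ itineraries, where $\zeta$ is Riemann's function. {\em The exponential growth rate of this number tends to $0$ with $\epsilon$.}

\begin{definition}
Given $\epsilon_0>0$, a sequence $v_{s-n},\dots,v_s$ of nonzero elements of $\Gamma$ is {\em sparse for $\psi$} on $(s,n)$ if its cost is at most $\epsilon_0n$ and
$$\|v_s\|_s\leq e^{\epsilon_0n},\qquad|\langle\psi,v_{s-n}\rangle|\leq e^{\epsilon_0n}\max_{j\leq s-n}\|\psi\|_j.$$
\end{definition}

\begin{pp}\label{sparse}
For $\epsilon_0$ small enough, the existence of a sequence which is sparse for $\psi$ on $(s,n)$ is rare.
\end{pp}
\pf
Let $n_1=\lfloor\theta n\rfloor$ and $i=s-n_1$, where $\theta$ is small and $\epsilon_0$ is much smaller than $\theta$. Outside a rare event we have the following three properties:
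\begin{itemize}
\item $\max_{j\leq s-n}\|\psi\|_j\leq e^{-c_0n/2}\|\psi\|_i$, by Corollary \ref{rare}(a);
\item $\ell_i\geq e^{-\epsilon_0n}$;
\item the conclusion of Lemma \ref{dio} holds at level $i$ with $m=3\Lambda n_1$.
\end{itemize}

A sparse sequence has $\|v_i\|_i\leq e^{2\Lambda n_1}$. Its itinerary and $u_i$ determine $v_i-v_{s-n}$, hence determine $\langle\psi,v_i\rangle$ up to $e^{(\epsilon_0-c_0/2)n}\|\psi\|_i$. For $\theta$ small, the third property shows that at most one $v_i$ is possible. So for each itinerary there is one sequence of $\cF_j$-measurable nonzero vectors, $i\leq j\leq s$, which coincides with any sparse sequence having this itinerary.

As $v_j\neq0$, we have $\log(\|v_{j-1}\|_j/\|v_j\|_j)\leq\cost_j(v_j-v_{j-1})$. Therefore
$$\sum_{i\leq j<s}\log\frac{\|v_j\|_{j+1}}{\|v_j\|_j}\leq\log\frac{\|v_s\|_s}{\|v_i\|_i}+\epsilon_0n\leq3\epsilon_0n<c_0n_1.$$
By Corollary \ref{rare}(a) this has probability at most $Ce^{-cn_1}$. For $\epsilon_0$ small we can sum over the itineraries.\qed

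\section{Two geometric properties}

\subsection{Rectangles which do not close}
We say that the rectangle of width $a$ and height $t$ {\em closes} at $p$ if $\varphi_t\chi_ap=\chi_a\varphi_tp$ and the class in $\Gamma$ of the resulting closed curve is zero. In the next statement the surface $M'$ may be arbitrarily degenerate.

\begin{pp}\label{rect}
For every compact $K\subset\cM$ there is $c_2>0$ with the following property. Suppose $U_1\geq1$ and $g_{-\log U_1}M'\in K$. Then, for some $|a|\leq U_1^2/c_2$, the set of points of $M'$ where the rectangle of width $a$ and height $1$ closes has measure at most $1-c_2$.
\end{pp}
\pf
Suppose we have a sequence of counterexamples with $c_2\to0$. All objects below depend on the index of this sequence, which we omit, and limits are taken along an ultrafilter. We write $U\lesssim U'$ if $U/U'$ is bounded. By assumption, rectangles of height $1$ and width $\lesssim U_1^2$ close outside sets whose measure tends to $0$.

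We call $g_{-\log U}M'$ the {\em frame} $U$. For a cohomology class $\xi$, take minima over its closed representatives $G\,dy+B\,dx$, written in the coordinates of $M'$:
$$N_U(\xi)^2=\min\big(\|G\|_2^2+U^4\|B\|_2^2\big),\qquad n_U(\xi)=U^{-2}N_U(\xi).$$
These are the Hodge norm of the frame $U$, multiplied respectively by $U$ and $1/U$. They are dual for the intersection form, and $n_U$ is nonincreasing in $U$. Let $\pi'$ be the projection on the sum $H'$ of the conjugates of $H^{\id}$ other than $H^{\id}$; it is orthogonal in every frame.

Let $\mathcal L$ be the closure of the uniformly bounded sequences in the ultraproduct of the spaces $L^2(M')$. A sequence which is bounded in $L^2$ is identified with its projection on $\mathcal L$; this projection is not affected by changes on sets whose measure tends to $0$. Let $\cI\subset\mathcal L$ be the space of elements invariant by $\varphi_\tau$ for all sequences $|\tau|\leq1$, and let $P$ be the orthogonal projection on $\cI$. It is the only weak limit point, as $l\to\infty$, of the operators $A_l=\frac1l\int_0^l\varphi_\tau\,d\tau$. Let $\cI_U\subset\cI$ consist of the elements which are also invariant by $\chi_a$ for all sequences $|a|\leq U^2$.

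\smallskip
{\em Step 1. If $U\lesssim U_1$, $\xi\in H$, and $G\,dy+B\,dx$ represents $\xi$ with $\|G\|_2+U^2\|B\|_2\lesssim1$, then $PG\in\cI_U$.}

Integrate the form around $l$ closing rectangles stacked above each other. Outside a set whose measure tends to $0$, this gives
$$(A_lG)\circ\chi_a-A_lG=\frac1l\int_0^a(B\circ\chi_r\circ\varphi_l-B\circ\chi_r)\,dr.$$
For $|a|\leq U^2$ the right side has norm $O(1/l)$, which proves the claim.

\smallskip
Let $\mathcal C$ be the family of maximal cylinders of $M'$ whose area does not tend to $0$ and whose core curve $\gamma$ has holonomy tending to $0$. Their moduli tend to infinity, so they are disjoint and $\mathcal C$ is finite. Let $U_0$ be the largest $1/|y(\gamma)|$ in $\mathcal C$, or $1$ if $\mathcal C$ is empty. There is no short curve in the frame $U_1$, so $U_0\lesssim U_1$. Multiplying $U_1$ by a constant, we suppose $U_0\leq U_1$.

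\smallskip
{\em Step 2. If $U_0\leq U\leq U_1$ and $F\in\cI_U$, then in the frame $U$ the forms $F\,dx$ and $F\,dy$ are asymptotically harmonic.}

We use the coordinates of the frame $U$; there $F$ is invariant by vertical and horizontal translations of length $U$. We must show that $\langle F,\partial w\rangle\to0$ for both partial derivatives of any functions $w$ with $\|\nabla w\|_2\leq1$.

The surface is covered by a bounded number of pieces, which are convex flat sets of bounded diameter or cylinders of modulus at least $1$ (see \cite{ms}). Indeed, points at distance more than $2$ from $\Sigma$ lie in such cylinders, and the rest is cut along Voronoi cells. A cylinder whose area does not tend to $0$ has circumference $\gtrsim1/U$. This is clear if its holonomy in $M'$ does not tend to $0$, and otherwise follows from $U\geq U_0$. So all the pieces whose area does not tend to $0$ have diameter $\lesssim U$.

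By the Poincar\'e inequality, $w/U$ is at bounded distance in $L^2$ from a constant on each of these pieces. Group the pieces whose constants are at bounded distance from each other, and subtract from $w/U$ one constant for each group. We get a function $w'$ bounded in $L^2$.

The function $Z=(w\circ\chi_U-w)/U$ is an average of translates of $\partial_xw$. So it is bounded in $L^2$, and the points sent by $\chi_U$ to another group have measure tending to $0$. Thus $Z=w'\circ\chi_U-w'$ in $\mathcal L$, and by invariance of $F$ we get $\langle F,\partial_xw\rangle=\langle F,Z\rangle=0$. The vertical derivative is treated in the same way.

\smallskip
{\em Step 3. There is $\xi\in H'$, with a representative as in Step 1 for $U=U_0$, such that $PG\neq0$.}

We first claim that if the area and circumference of a cylinder, in some frame, stay away from $0$ and $\infty$, then its core $\gamma$ has $\|\pi'\gamma\|\not\to0$. Let $v\in\Gamma$ be its class. The norm of $v$ is bounded above, by the modulus, and below, by the holonomy. The extremal length of $\gamma$ is bounded above and below, so $\gamma$ converges to a curve on a component of the Deligne--Mumford limit. The harmonic representative of $v$ converges to a harmonic form on the normalization of this component. This form is nonzero, since $|\int_\gamma*v|=\|v\|^2$; so it has a nonzero period on some closed curve.

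If $\pi'v\to0$, then for $\alpha$ in the order of $k$ the ratio of the periods of $\alpha\cdot v$ and $v$ on this curve tends to the real number $\alpha$. But these periods are rational with bounded denominators. This is impossible for $\alpha\notin\Q$, and the claim is proved.

If $\mathcal C\neq\emptyset$, take the cylinder which defines $U_0$. Its indicator function is in $\cI$, because $x(\gamma)\to0$. In the frame $U_0$ it is asymptotically vertical, of circumference $1$. The claim gives $\xi$ such that the integral of $G$ on the cylinder does not tend to $0$. Hence $PG\neq0$.

If $\mathcal C=\emptyset$, no area is lost in the limit of $M'$, so some component of this limit is a translation surface of positive area. On it $\varphi_1$ commutes almost everywhere with the horizontal flow, and is therefore a translation automorphism. If the genus is at least $2$, this automorphism has finite order; then there is a vertical cylinder, and we conclude as before. If the genus is $1$, the indicator function of the component is in $\cI$. The claim gives a unit class of $H'$ whose limit on this torus is a nonzero constant form. This class or its Hodge star has $PG\neq0$.

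\smallskip
{\em Step 4. Conclusion.}

For $F\in\cI_{U_0}$, let $\xi_F$ be the class of the harmonic projection of $F\,dx$ in the frame $U_0$. By Step 2 it has a representative $G'dy+B'dx$ with $\|B'-F\|_2+U_0^{-2}\|G'\|_2\to0$. This has two consequences, for $U_0\leq U\leq U_1$.
\begin{itemize}
\item For $\xi$ and $G$ as in Step 1, $\langle\xi,\xi_F\rangle=\pm\langle G,F\rangle$ in the limit.
\item If $F\in\cI_U$, then $n_U(\xi_F)\to\|F\|$, by Step 2.
\end{itemize}
In particular $\dim\cI_{U_0}$ is at most twice the genus, and the decreasing family $\cI_U$ takes finitely many values.

Fix $F=PG\neq0$ from Step 3; it is in $\cI_{U_0}$ by Step 1. Put $\nu(U)=\lim n_U(\pi'\xi_F)$. Then $\nu(U_0)>0$, because $\langle G,F\rangle=\|F\|^2$. Let $F_U$ be the projection of $F$ on $\cI_U$. By Step 1, $F$ and $F_U$ have the same scalar product with every $G$ of that step, so $\nu(U)=\lim n_U(\pi'\xi_{F_U})$.

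Suppose $\cI_U=\cI_{U'}$. Then $n_U(\xi_{F_U})$ and $n_{U'}(\xi_{F_U})$ both tend to $\|F_U\|$. The norms of the two orthogonal components of $\xi_{F_U}$ are nonincreasing, so each has the same limit at $U$ and at $U'$. Thus $\nu(U)=\nu(U')$, and $\nu$ takes finitely many values. As $n_U$ is continuous in $U$ for each index, the intermediate value theorem gives $\nu(U_1)=\nu(U_0)>0$.

But in the frame $U_1$ the surfaces converge to a connected surface, so $\cI_{U_1}$ consists of constants. Since $\pi'x=0$, we get $\nu(U_1)=0$, a contradiction.\qed

\subsection{Pairs of orbits}
For two points $p,p'$ and a closed form $\beta'$, put
\begin{equation}\label{psi}
\Psi(\tau)=\int_p^{\varphi_\tau p}\beta'-\int_{p'}^{\varphi_\tau p'}\beta',
\end{equation}
the integrals being taken along the orbits.

\begin{pp}\label{pairs}
Let $\delta>0$. There is an increasing family of open sets $\cG_L\subset\cM$, whose union contains a $g_t$-invariant set of full measure, with the following properties. Let $p,p'$ be points of a surface $M'\in\cG_L$, with regular orbits and at distance more than $\delta$, and let $\theta>0$.
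\begin{itemize}
\item[(i)] Suppose the integrals of $\beta'$ on horizontal segments of length at most $1$ are bounded by $\theta$, and $|\Psi(\tau)|\leq\theta$ for $|\tau|\leq L$. Then the class of $\beta'$ is within $L\theta$ of $\R y$.
\item[(ii)] Suppose a continuous function $g$ satisfies $|g\circ\chi_a-g|\leq\theta$ for $|a|\leq1$, and $\int_{-L}^L|g(\varphi_\tau p)-g(\varphi_\tau p')|\,d\tau\leq\theta$. Then $H_1(M';\Z)$ has a basis of classes $\gamma$ with $\|\gamma\|\leq L$ and $\|g\circ\varphi_{y(\gamma)}-g\|_1\leq L\theta$.
\end{itemize}
\end{pp}
\pf
Let $\Pi\subset\R^2$ be the group generated by the holonomies of the paths with endpoints in $\Sigma$. Let $\Omega$ be the set of primitive surfaces of $\cM$ for which both coordinates are injective on $\Pi$. It is $g_t$-invariant, and it has full measure because the equations of $\cM$ are real. It is enough to find, for each $M'\in\Omega$, a neighbourhood on which (i) and (ii) hold with a common $L$.

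The surface $M'$ has no vertical saddle connection, so its vertical flow is minimal. To {\em slide} a vertical segment is to translate it horizontally, by at most $1$, across a rectangle free of singularities. The following two facts hold, with uniform constants, on a neighbourhood of $M'$.

(A) There are $0<\rho<1/2$, closed curves $\gamma_i$ generating the homology, and horizontal segments $J_i$, with two properties. For $m\in J_i$, the vertical segment of length $\rho$ above $m$ slides to the one above $\varphi_{y(\gamma_i)}m$, the closed curve so formed being $\gamma_i$. Every regular point is reached from each $J_i$ in bounded time. This is seen on the towers of a first return map.

(B) There is $r$ such that every regular vertical segment of length $1$ slides into any given regular vertical segment of length $r$. Indeed, as there is no vertical saddle connection, the first segment has a free strip of definite width on one side; by minimality the second one runs through it.

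Given two vertical paths $q,q'$, a {\em move} is a slide between regular subsegments of them, or the exchange of $q(J)$ and $q'(J)$ for an interval of times $J$. We shall prove:

(C) If $q,q'$ are bi-infinite vertical paths in $M'$ with $q(0)\neq q'(0)$, a finite sequence of moves carries some segment of $q$ of length $r+1$ to its translate along $q$ by a number $z$, $0<z<\rho$.

Each path meets $\Sigma$ at most once. So there is a half-line of times, say towards $+\infty$, on which they are regular and distinct. For some $r'>0$, there is a set of times with bounded gaps at which the next $r+2$ units of both paths stay at distance $r'$ from $\Sigma$.

Take two such times at which the positions of the pair are very close, differing by $(a,b)$ for $q$ and by $(a',b')$ for $q'$. If $b\neq b'$, two exchanges and two slides give (C) with $z=|b-b'|$. If $b=b'$, then $a=a'$, because $(a-a',b-b')\in\Pi$. Suppose this always happens. Then, at these times, $(q,q')$ lies in finitely many plaques of the foliation of $M'\times M'$ on which the flat coordinates of the two points differ by a constant.

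The leaves of this foliation, once completed, are translation surfaces, possibly of infinite type, which cover $M'$ by both projections. The holonomy of a path joining the two points, taken modulo $\Pi$, is a constant $w$ on each leaf. Since $x$ is injective on $\Pi$, we can choose $\tau$ such that the leaf $Z$ of $(q(\cdot),q'(\cdot+\tau))$ has $w\notin\Pi+(0,l)$ for all $l\neq0$. Then $Z$ has no vertical saddle connection. Indeed, one whose ends are singular in the same coordinate would project to a saddle connection of $M'$, and any other would give $w\in\Pi\pm(0,l)$, with $l$ its length.

As $\varphi_\tau$ is a piecewise translation, the new half-orbit stays in a compact part of $Z$. It is not periodic, so its closure is a subsurface bounded by vertical saddle connections \cite{mt}. (To apply this result, close up a compact polygonal neighbourhood by gluing a polygon along its boundary.) Hence $Z$ is compact. By (F4) and primitivity, its two projections differ by a translation automorphism of $M'$, which is trivial. Thus $q'(\cdot+\tau)=q$ on a half-line, and $\tau\neq0$.

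So moves can shift segments of $q$ by $\pm\tau$. Take a horizontal segment whose flow box of height $r+1+2|\tau|$ is free of singularities. Its return times generate $y(H_1(M';\Z))$, which has rank at least $2$; so one of them, $h$, is not in $\Q\tau$. Some segment of $q$ of length $r+1+2|\tau|$ then slides to its translate by $h$. Combining this slide with the shifts, we can iterate the irrational rotation by $h$ modulo $\tau$, and (C) follows.

A finite sequence of moves persists under small perturbations of the surface and the paths, if we shorten the segment to length $r$. By compactness we obtain, on a neighbourhood of $M'$ and for all pairs at distance more than $\delta$, a bounded number of moves at bounded times, with $z$ bounded below.

We prove (i). A move changes the integral of $\beta'$ on a segment by at most $2\theta$. So $\int_m^{\varphi_zm}\beta'=\kappa' z+O(\theta)$ for some constant $\kappa'$ and all $m$ in a segment of length $r$. By (B), this holds for all $m$ with a regular orbit. For $m\in J_i$ and $0\leq\tau\leq z$, the integral of $\beta'$ from $\varphi_\tau m$ to $\varphi_{\tau+y(\gamma_i)}m$ is $\int_{\gamma_i}\beta'+O(\theta)$. Its average over $\tau$ is $\kappa' y(\gamma_i)+O(\theta)$. Hence the class of $\beta'$ is $\kappa' y+O(\theta)$.

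We prove (ii). In the same way, the integral of $|g\circ\varphi_z-g|$ is $O(\theta)$ on every regular vertical segment of length $1$. For $m\in J_i$ and $0\leq\tau\leq z$ we have $|g(\varphi_{\tau+y(\gamma_i)}m)-g(\varphi_\tau m)|\leq\theta$. By the approximate $z$-periodicity, the integral of this quantity over any bounded range of $\tau$ is $O(\theta)$. Integrating over $J_i$ and using (A) gives $\|g\circ\varphi_{y(\gamma_i)}-g\|_1=O(\theta)$. The same bound follows for a basis made of bounded combinations of the $\gamma_i$.\qed

\section{Mild mixing}

\subsection{Separating levels}
We fix the remaining constants, in this order. Take $\epsilon_0\leq1$ from Proposition \ref{sparse}, and put $\epsilon_1=\epsilon_0/40T$. Then take a large compact set $K\subset\cM$, the constant $c_2$ of Proposition \ref{rect}, a number $\delta$ small in terms of $K$, $c_2$ and $\epsilon_1$, and finally large $L$ and $R$.

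\begin{definition}
A level $j$ is {\em good} if it is $R$-dominant and $M_j\in K\cap\cG_L$. A window $(s,n)$ is {\em regular} if at most $\epsilon_1n$ of its levels are not good, and none of its subwindows of length $\lfloor n/2\rfloor$ carries a sequence sparse for $y$.

Let $Y_j$ be the least $m\geq1$ such that
\begin{itemize}
\item $(s,n)$ is regular whenever $n\geq m$ and $j+n\leq s\leq j+n^2$;
\item no sequence is sparse for $\eta$ on $(j-1,n)$ when $m\leq n<j$.
\end{itemize}
\end{definition}

By Corollary \ref{rare} and Proposition \ref{sparse}, for $K$, $L$ and $R$ large it is rare that a window is not regular. So $Y_j>m$ has probability at most $Ce^{-cm}$. By Fatou's lemma, for almost every $u$ there is an infinite set of integers $n$ along which
\begin{equation}\label{fatou}
\sum_{j\leq n}Y_j^2=O(n).
\end{equation}

Now fix $u$ and a time $t>0$ for the vertical flow of $M_0$. We say that a level $j$ {\em separates} $p$ if it is good and the distance from $p$ to $\varphi_tp$ in $M_j$ is more than $\delta$. Let $S(p;s,n)$ be the number of levels of $(s,n)$ which separate $p$. In the next three lemmas, $(s,n)$ is regular and $n$ is larger than a constant independent of $u$ and $t$.

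\begin{lemma}\label{zero}
Let $J$ be a set of good levels which omits at most $4\epsilon_1n$ levels of $(s,n)$, and none of which separates $p_1$ or $p_2$. For $j\in J$ let $\alpha_j^i$ be a shortest path in $M_j$ from $p_i$ to $\varphi_tp_i$. Let $\xi$ be a chain of zero holonomy, of length at most $2$ in $M_s$, such that $\xi+\alpha_j^2-\alpha_j^1$ is a cycle, and let $v_j$ be the class of this cycle in $\Gamma$. Then $v_j=0$ for some $j\in J$ with $j\leq s-n/3$.
\end{lemma}
\pf
Extend $v_j$ by keeping it constant until the next element of $J$. If $i<j$ are consecutive in $J$, then $v_j-v_i$ is represented by closed curves of total length at most $4\delta e^{T(j-i)}$ in $M_j\in K$. As $\delta$ is small, $\|v_j-v_i\|_j\leq\frac12e^{T(j-i-1)}\ell_j$. So this difference is zero if $j=i+1$, and its cost is at most $2T(j-i-1)$ in general. The total cost is at most $8T\epsilon_1n$. Moreover $|y(v_j)|\leq2\delta e^{jT}$ for all $j$.

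Let $i$ be the lowest level with $v_i=0$, or $i=1+\max J$ if there is none. In both cases $\|v_{i-1}\|_{i-1}\leq Ce^{8T\epsilon_1n}$. If $i>s-n/3$, the sequence is sparse for $y$ on $(i-1,\lfloor n/2\rfloor)$, which contradicts regularity.\qed

\begin{lemma}\label{top}
If $e^{(s-1)T}<t\leq e^{sT}$, then $S(p;s,n)>\epsilon_1n$ on a set of measure at least $c_2/4$.
\end{lemma}
\pf
Suppose not. Choose a good level $j_0$ with $s-n/10\leq j_0<s$, and apply Proposition \ref{rect} to $g_{\log t}M_0$ with $U_1=te^{-j_0T}$. We get a width $a$, measured in $M_0$, for which the rectangle of height $t$ closes on a set of measure at most $1-c_2$. At a level $j\leq s-n/3$ this width is at most $e^{(s+j-2j_0)T}/c_2<\delta$.

The $3\delta$-neighbourhood of $\Sigma$ has area at most $C\delta^2$ at every level. So, outside a set of measure $c_2/4$, a point lies in it for at most $\epsilon_1n$ levels of the window. The points $p_1$ with this property such that both $p_1$ and $p_2=\chi_ap_1$ have $S\leq\epsilon_1n$ form a set of measure greater than $1-c_2$.

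For such a point apply Lemma \ref{zero}, with $\xi$ the difference of the two orbit segments of length $t$, omitting from $J$ the levels where $p_1$ is within $3\delta$ of $\Sigma$. At the level $j$ obtained, $\alpha_j^1$ and $\alpha_j^2$ lie in an embedded flat disc and have the same holonomy. So $\varphi_tp_2=\chi_a\varphi_tp_1$, and the class of the rectangle is $\pm v_j=0$. Thus the rectangle closes at $p_1$, a contradiction.\qed\\

We call $p$ {\em critical} for $(s,n)$ if $S(p;s,n)\leq\epsilon_1n$ and $S(p;s,\lfloor n/4\rfloor)\geq\epsilon_1n/10$.

\begin{lemma}\label{crit}
The critical points have measure at most $Cn^{-4}$.
\end{lemma}
\pf
Fix $p$ with a regular orbit. Let $E$ be the set of $\tau\in I=[0,e^{sT}]$ for which $\varphi_\tau p$ is critical. It is enough to show that $|E|\leq Cn^{-4}|I|$. Define $\Psi$ by \eqref{psi} for the points $p$, $\varphi_tp$ and the form $\beta$.

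For $\tau_1,\tau_2\in E$, apply Lemma \ref{zero} to $p_i=\varphi_{\tau_i}p$, with $\xi$ the orbit segment from $p_1$ to $p_2$ minus its image by $\varphi_t$. We get $|\Psi(\tau_1)-\Psi(\tau_2)|\leq2o_j$ for some $j\leq s-n/3$. So, for every good level $i$ of $(s,\lfloor n/4\rfloor)$, the oscillation of $\Psi$ on $E$ is at most $2Re^{-c_0n/12}\|\eta\|_i$.

Let $\tau\in E$, and let $i$ be such a level which separates $\varphi_\tau p$. Horizontal unit segments of $M_i$ have integrals at most $o_0\leq Re^{-c_0i}\|\eta\|_i$, and $\eta$ is orthogonal to $y$. By Proposition \ref{pairs}(i), there is $\tau'$ with
$$|\tau'-\tau|\leq Le^{iT},\qquad|\Psi(\tau')-\Psi(\tau)|\geq c\|\eta\|_i.$$
On an interval of length $e^{(i-l)T}$, $\Psi$ varies by at most $2o_{i-l}\leq2Re^{-c_0l}\|\eta\|_i$. Choosing a large constant $l$, we see that $\dist(\tau',E)$ is comparable to $e^{iT}$.

Consider the maximal dyadic intervals $Q\subset CI$ with $\dist(Q,E)\geq|Q|$, where $CI$ denotes the concentric dilate of $I$. They are disjoint. The one which contains $\tau'$ has length comparable to $e^{iT}$, and $\tau\in CQ$. Therefore $\sum_Q1_{CQ}\geq cn$ on $E$. If $w\geq0$ has maximal function $w^*$, then
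$$\int w\sum_Q1_{CQ}\leq C\sum_Q\int_Qw^*\leq C|I|^{1/4}\|w\|_{4/3}.$$
So $\|\sum_Q1_{CQ}\|_4^4\leq C|I|$, and the lemma follows.\qed

\begin{pp}\label{descent}
Let $m$ be large enough and $Y_j\leq m$. For every large enough $t$, some level in $[j,j+3m]$ separates a set of points of measure at least $c_2/32m$.
\end{pp}
\pf
For $s\geq j+m$ put $n(s)=\max(m,\lceil\sqrt{s-j}\,\rceil)$. All the windows $(s,n(s))$ are regular. By Lemma \ref{crit}, the points which are critical for one of them have measure at most $C/m^2\leq c_2/8$. By Lemma \ref{top}, there remains a set of measure at least $c_2/8$ of points $p$ which are critical for none of them and satisfy
\begin{equation}\label{many}
S(p;s,n(s))>\epsilon_1n(s)
\end{equation}
for some $s\geq j+m$.

Suppose \eqref{many} holds with $s\geq j+3m$. The window $(s,n(s))$, without its top level, is covered by five consecutive windows $(s',\lfloor n(s')/4\rfloor)$ with $j+m\leq s'<s$. One of them contains at least $\epsilon_1n(s')/10$ levels which separate $p$. As $p$ is not critical, \eqref{many} holds at $s'$. By descent it holds for some $s<j+3m$. Thus each of these points is separated by a level of $[j,j+3m]$.\qed

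\subsection{Frequencies}
Let $\dist_j$ be the distance defined by $\|\ \|_j$.

\begin{pp}\label{ek}
For almost every $u$, there is no $\lambda\neq0$ such that
$$\frac1n\sum_{j\leq n}\min(1,\dist_j(\lambda y,\Gamma))\to0$$
along a sequence of integers $n$ satisfying \eqref{fatou}.
\end{pp}
\pf
By Corollary \ref{rare}(a), the count of itineraries and the Borel--Cantelli lemma, there is $\epsilon>0$ such that almost every $u$ has the following property. Given $j_0$ and $v_{j_0}$, for all large $n$, every sequence $v_{j_0},\dots,v_n$ of nonzero elements of $\Gamma$ of cost at most $\epsilon n$ satisfies
\begin{equation}\label{grow}
\sum_{j_0\leq j<n}\log\frac{\|v_j^\sigma\|_{j+1}}{\|v_j^\sigma\|_j}\geq c_0(n-j_0).
\end{equation}

Suppose $\lambda$ exists, and let $n$ run along the given sequence. Call $j$ {\em close} if $\dist_j(\lambda y,\Gamma)\leq\min(1,e^{-2\Lambda}\ell_j/4)$. There is a good level within $Y_j$ of $j$, so $\ell_j\geq ce^{-\Lambda Y_j}$. Hence all levels up to $n$, except $o(n)$, are close.

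At a close level let $v_j$ be the point of $\Gamma$ nearest to $\lambda y$, and keep it until the next close level. Then $v_j\neq0$ from some close level $j_0$ on. At close levels $\|v_j^\sigma\|_j\leq1$, because $y\in H^{\id}$. For consecutive close levels $i<j$,
$$\|v_j-v_i\|_j\leq\tfrac14\big(1+e^{2\Lambda(j-i-1)}\big)\ell_j,$$
so the cost up to $n$ is $o(n)$.

We now erase the loops of $v_{j_0},\dots,v_n$: starting from $j_0$, we keep each value until its last occurrence. This only removes some of the jumps. The new sequence is made of $o(n)$ runs, with distinct values, each beginning at a close level.

For a run which begins at $j$, has length $g$ and value $v$, put $d'=-\log\|v^\sigma\|_j\geq0$. Its contribution to \eqref{grow} is at most $\min(d',\Lambda g)+C$ plus the cost of the next jump; for the last run, this cost is replaced by $o(n)$. Therefore $\sum\min(d',\Lambda g)\geq c_0n/2$ for large $n$.

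Taking the norm to $\Q$ of a nonzero coordinate of $v^\sigma$ gives $\|v^\sigma\|_0\geq c\|v\|_0^{-C}$, so $d'\leq Cj$ for large $j$. Put $m=\lfloor\theta\min(d',g)\rfloor$, with $\theta>0$ so small that $\Lambda m\leq d'$, $m\leq g$, and $m\leq j/4$ for large $j$. Then the sum of the $m$ over all runs is at least $cn$. We bound it from above, given a large constant $A$.
\begin{itemize}
\item The runs with $m\leq A$, and those which begin before a fixed level, contribute $o(n)$.
\item Consider the runs for which the cost in $[j-m,j]$ exceeds $\epsilon_0m/2$. At each of the first $m$ levels of such a run, the maximal function of the cost is at least $\epsilon_0/6$. By the maximal inequality these runs contribute $o(n)$.
\item For any other run, the vectors $v-v_l$, $j-1-m\leq l\leq j-1$, are nonzero. For $l=j-1-m$ we have $|\langle\eta,v\rangle|\leq\|\eta\|_l\|v^\sigma\|_l\leq e^\Lambda\|\eta\|_l$. Looking at the beginning of the run of $v_l$, we have also $|\langle\eta,v_l\rangle|\leq\max_{i\leq l}\|\eta\|_i$. The last vector is the jump at $j$, of norm at most $Ce^{\epsilon_0m/2}$. So these vectors form a sequence sparse for $\eta$ on $(j-1,m)$, and $Y_j>m>A$. By \eqref{fatou} these runs contribute $O(n/A)$.
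\end{itemize}
For $A$ large this is a contradiction.\qed

\subsection{End of the proofs}

\noindent{\bf Proof of Theorem \ref{main}}\\
By (F1), Proposition \ref{rig} and Lemma \ref{cov}, it remains to prove mild mixing when $k\neq\Q$ and $M$ is primitive. Take $u$ such that the vertical flow of $M_0$ is ergodic, \eqref{fatou} holds along a sequence, and Proposition \ref{ek} applies. Let $f$ be a rigid function, which we may suppose bounded, and let $\sigma_f$ be its spectral measure.

Fix a large $m$, a number $\theta>0$, and a Lipschitz function $g$ with $\|f-g\|_1\leq\theta$. Let $j$ be a large level with $Y_j\leq m$. Choose $t$ so large that Proposition \ref{descent} applies, and such that $\|f\circ\varphi_t-f\|_1\leq\theta$. Some level $i\in[j,j+3m]$ separates a set of measure at least $c_2/32m$. By Markov's inequality, this set contains a point $p$ with a regular orbit such that
$$\int_{-L}^L|g(\varphi_{\tau e^{iT}}p)-g(\varphi_{\tau e^{iT}+t}p)|\,d\tau\leq C_m\theta,$$
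where $C_m$ does not depend on $j$ or $\theta$. For $j$ large, $g$ varies by less than $\theta$ on horizontal unit segments of $M_i$.

By Proposition \ref{pairs}(ii), there is a basis of $H_1(M;\Z)$, of bounded norm at level $i$, whose elements satisfy $\|f\circ\varphi_{y(\gamma)}-f\|_1\leq C_m\theta$. As $f$ is bounded, this gives
$$\int|e^{2\pi\sqrt{-1}\,\lambda y(\gamma)}-1|^2\,d\sigma_f(\lambda)\leq C_m\theta.$$
The distance at level $i$ from $\lambda y$ to $H^1(M;\Z)$, and hence to $\Gamma$, is at most a constant times the largest distance of the $\lambda y(\gamma)$ to $\Z$. Since $\theta$ is arbitrary,
$$\int\min(1,\dist_j(\lambda y,\Gamma))\,d\sigma_f(\lambda)\to0\quad\text{as }j\to\infty\text{ with }Y_j\leq m.$$
Along the sequence of \eqref{fatou}, the levels with $Y_j>m$ have density $O(m^{-2})$. So the Ces\`aro averages of these integrals tend to $0$. Along a subsequence, the limit in Proposition \ref{ek} then holds for $\sigma_f$-almost every $\lambda$. Hence $\sigma_f$ is carried by $0$, and $f$ is constant by ergodicity.\qed\\

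\noindent{\bf Proof of Corollary \ref{g2}}\\
By C. McMullen's classification \cite{mc}, an orbit closure in genus two is either a stratum or contained in a locus of eigenforms of some discriminant $\Delta$. Its field of definition is $\Q$ in the first case and $\Q(\sqrt\Delta)$ in the second.\qed\\

Theorem \ref{main} is a statement on flows and on almost every direction. It does not describe the exceptional directions. Nor does it decide the rigidity of the interval exchanges obtained as first return maps, since inducing does not preserve rigidity.

\begin{thebibliography}{99}

\bibitem{aw} P. APISA, A. WRIGHT: Marked points on translation surfaces, Geom. Topol. 25 (2021), 2913--2961.

\bibitem{acf} F. ARANA-HERRERA, J. CHAIKA, G. FORNI: Weak mixing in rational billiards, preprint (2024).

\bibitem{ad} A. AVILA, V. DELECROIX: Weak mixing directions in non-arithmetic Veech surfaces, J. Amer. Math. Soc. 29 (2016), 1167--1208.

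\bibitem{af} A. AVILA, G. FORNI: Weak mixing for interval exchange transformations and translation flows, Ann. of Math. 165 (2007), 637--664.

\bibitem{bs} A. BUFETOV, B. SOLOMYAK: The H\"older property for the spectrum of translation flows in genus two, Israel J. Math. 223 (2018), 205--259.

\bibitem{ce} J. CHAIKA, A. ESKIN: Every flat surface is Birkhoff and Oseledets generic in almost every direction, J. Mod. Dyn. 9 (2015), 1--23.

\bibitem{efw} A. ESKIN, S. FILIP, A. WRIGHT: The algebraic hull of the Kontsevich--Zorich cocycle, Ann. of Math. 188 (2018), 281--313.

\bibitem{emm} A. ESKIN, M. MIRZAKHANI, A. MOHAMMADI: Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space, Ann. of Math. 182 (2015), 673--721.

\bibitem{fh1} S. FERENCZI, P. HUBERT: Rigidity of square-tiled interval exchange transformations, J. Mod. Dyn. 14 (2019), 153--177.

\bibitem{fh2} S. FERENCZI, P. HUBERT: Rigidity of generalized Veech 1969/Sataev 1975 extensions of rotations, preprint (2020).

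\bibitem{fi} S. FILIP: Semisimplicity and rigidity of the Kontsevich--Zorich cocycle, Invent. Math. 205 (2016), 617--670.

\bibitem{fo} G. FORNI: Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, Ann. of Math. 155 (2002), 1--103.

\bibitem{fll} K. FR\k{A}CZEK, M. LEMA\'NCZYK, E. LESIGNE: Mild mixing property for special flows under piecewise constant functions, Discrete Contin. Dyn. Syst. 19 (2007), 691--710.

\bibitem{kms} S. KERCKHOFF, H. MASUR, J. SMILLIE: Ergodicity of billiard flows and quadratic differentials, Ann. of Math. 124 (1986), 293--311.

\bibitem{ms} H. MASUR, J. SMILLIE: Hausdorff dimension of sets of nonergodic measured foliations, Ann. of Math. 134 (1991), 455--543.

\bibitem{mt} H. MASUR, S. TABACHNIKOV: Rational billiards and flat structures, Handbook of dynamical systems, Vol. 1A, 1015--1089, North-Holland, 2002.

\bibitem{mc} C. McMULLEN: Dynamics of $SL_2(\R)$ over moduli space in genus two, Ann. of Math. 165 (2007), 397--456.

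\bibitem{mo} M. M\"OLLER: Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve, Invent. Math. 165 (2006), 633--649.

\bibitem{rob} D. ROBERTSON: Mild mixing of certain interval exchange transformations, Ergodic Theory Dynam. Systems 39 (2019), 248--256.

\bibitem{ve} W. A. VEECH: The metric theory of interval exchange transformations I. Generic spectral properties, Amer. J. Math. 106 (1984), 1331--1359.

\bibitem{w1} A. WRIGHT: The field of definition of affine invariant submanifolds of the moduli space of abelian differentials, Geom. Topol. 18 (2014), 1323--1341.

\bibitem{w2} A. WRIGHT: Cylinder deformations in orbit closures of translation surfaces, Geom. Topol. 19 (2015), 413--438.

\end{thebibliography}
\end{document}
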